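# The crossing number is superlinear and subquadratic in the odd crossing number

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the crossing number of a graph is not bounded by any constant multiple of its odd crossing number. The examples are cubic expanders on $N$ vertices with crossing number $\Theta(N^2)$ and odd crossing number $\Theta(N^2/\log N)$, which is the smallest possible order for cubic expanders. We also prove that a graph with odd crossing number $k\ge2$ has crossing number $O(k^{9/5}\log k)$. This improves the quadratic bound proved by Pach and Tóth in 2000.

## 1. Introduction

Two distinct edges of a drawing form an *odd pair* if they cross an odd number of times. The crossing number $\operatorname{cr}(G)$, pair crossing number $\operatorname{pcr}(G)$ and odd crossing number $\operatorname{ocr}(G)$ are the minimum numbers of crossings, crossing pairs and odd pairs, respectively, in a drawing of $G$ in the plane. Clearly $\operatorname{ocr}\le\operatorname{pcr}\le\operatorname{cr}$.

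By the Hanani–Tutte theorem, $\operatorname{ocr}(G)=0$ implies $\operatorname{cr}(G)=0$. The quantitative version of this theorem concerns the function
$$\Phi(k)=\max\{\operatorname{cr}(G):\operatorname{ocr}(G)\le k\}.$$
The problem of its growth, and in particular whether it is linear, goes back to Pach and Tóth [9, 10]. See [14] for a survey and [5] for recent work.

**Previous results.** Pach and Tóth [9] proved $\Phi(k)\le 2k^2$. Pelsmajer, Schaefer and Štefankovič [13] found graphs with $\operatorname{ocr}\le(\sqrt3/2+o(1))\operatorname{pcr}$, and Tóth [16] improved the constant to $0.855$. To my knowledge, neither a superlinear lower bound nor a subquadratic upper bound on $\Phi$ was known. For the larger parameter $\operatorname{pcr}$, Solé Pi [15] proved $\operatorname{cr}=O(\operatorname{pcr}^{3/2})$. For cubic expanders on $N$ vertices, the known lower bound was $\operatorname{ocr}=\Omega(N^2/\log^2N)$, from inequality (B2) below.

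**New results.** Call a graph a *$\gamma$-expander* if
$$\sum_{vw\in E}(\varphi(v)-\varphi(w))^2\ge\gamma\sum_v\varphi(v)^2$$
for every real function $\varphi$ on its vertices with sum zero. Throughout, $\log$ is to base 2.

**Theorem 1.** There is $\gamma>0$ such that, for every sufficiently large integer $g$, there is a simple cubic $\gamma$-expander $G$ on $N=(4g-2)2^g$ vertices with
$$\operatorname{ocr}(G)\le\frac{5N^2}{\log N}\qquad\text{and}\qquad \operatorname{cr}(G)\ge\operatorname{pcr}(G)=\Omega(N^2).$$
Consequently $\Phi(k)=\Omega(k\log k)$, and both $\operatorname{cr}/\operatorname{ocr}$ and $\operatorname{pcr}/\operatorname{ocr}$ are unbounded.

**Theorem 2.** $\Phi(k)=O(k^{9/5}\log k)$.

**Theorem 3.** For every $\gamma>0$ there is $c>0$ such that every cubic $\gamma$-expander $G$ on sufficiently many vertices $N$ has $\operatorname{ocr}(G)\ge cN^2/\log N$.

**Method.** The starting point is the bisection method in the form given by Kaufmann, Pach, Tóth and Ueckerdt [6]. They take a drawing style that survives edge deletions and vertex splits, control the degrees by splitting vertices, and bisect recursively within that style.

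Theorem 2 adapts this scheme to the style in which each edge lies in at most one odd pair. We use the decomposition to construct a drawing, rather than to count edges.

The engine of the scheme is an inequality between bisection width and crossings. Theorem 1 shows that its logarithm-free form fails for odd pairs. Since that form holds for ordinary crossings, bisection width separates the two parameters.

## 2. Preliminaries

Drawings are in general position: no edge passes through a vertex, edge interiors meet in finitely many proper crossings, and no three edges cross at one point. Two edges are *independent* if they have no common endpoint.

A self-crossing of an edge can be removed by a local reconnection that keeps the edge a single curve and preserves its crossings with other edges. We do this without further mention.

Suppose a vertex $w$ is not an endpoint of an edge $e$. To *pull $e$ over $w$* is to extend a thin finger from $e$ around $w$. This standard move changes the crossing parity of $e$ with each non-loop edge at $w$, and changes no other parity.

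The *bisection width* $b(G)$ is the least number of edges between the two parts of a vertex partition in which each part has at most two thirds of the vertices. We use the following known results for simple $n$-vertex graphs.

* **(B1)** $b(G)=O\big(\sqrt{\operatorname{pcr}(G)+\sum_v\deg(v)^2}\big)$ [15]. The version with $\operatorname{cr}$ is classical [8].
* **(B2)** $b(G)=O\big(\log n\,\sqrt{\operatorname{ocr}(G)+\sum_v\deg(v)^2}\big)$ [11]; see also [7].
* **(HT)** Every drawing of $K_{3,3}$ contains an odd pair of independent edges [18].
* **(E)** For some $\gamma_0>0$, simple cubic $\gamma_0$-expanders exist on every sufficiently large even number of vertices. This follows from [3] and the discrete Cheeger inequality [2].

## 3. Proof of Theorem 1

We construct a large covering graph of an expander. The cover is chosen so that it still expands, while almost all of its odd pairs can be cancelled by pulling edges over vertices.

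Let $X=(V,E)$ be a cubic $\gamma_0$-expander with $n=4g-2$ vertices, so $|E|=6g-3$. Identify edge sets with vectors in $\mathbb F_2^E$, and write $\perp$ for orthogonality under the standard dot product. The cycle space $Z$ has dimension $|E|-n+1=2g$, and $Z^\perp$ is the space of cuts.

### 3.1 A symplectic form

Fix a straight-line drawing of $X$ in general position. Put $M(e,f)=1$ if $e$ and $f$ cross, and $M(e,f)=0$ otherwise. This matrix is symmetric with zero diagonal, so it defines an alternating bilinear form on $\mathbb F_2^E$.

Let $e_1,f_1,\dots,e_g,f_g$ be the edges outside a spanning tree. Obtain $A$ from $M$ by adding $t_i\in\mathbb F_2$ to the entries $(e_i,f_i)$ and $(f_i,e_i)$, for each $i$.

Consider the Gram matrix of $A|_Z$ in the basis of fundamental cycles. The variable $t_i$ occurs only in the two entries corresponding to $(e_i,f_i)$ and $(f_i,e_i)$. Hence the Pfaffian is multilinear in $t_1,\dots,t_g$, and the coefficient of $t_1\cdots t_g$ is 1. A nonzero multilinear polynomial does not vanish on all of $\mathbb F_2^g$. We may therefore fix the $t_i$ so that $A|_Z$ is nondegenerate.

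**Lemma 4.** There is a $g$-dimensional subspace $U\subset Z$ such that $A$ vanishes on $U\times U$ and every $x\in U^\perp\setminus Z^\perp$ has more than $|E|/50$ nonzero coordinates.

*Proof.* We use a Gilbert–Varshamov argument, as for quantum codes [4]. Choose $U$ uniformly among the Lagrangian subspaces of $(Z,A)$, that is, the $g$-dimensional subspaces on which $A$ vanishes. The symplectic group is transitive on nonzero vectors. So a fixed nonzero $z\in Z$ lies in $U$ with probability $(2^g-1)/(4^g-1)<2^{-g}$.

If $x\notin Z^\perp$, the functional $z\mapsto x\cdot z$ on $Z$ equals $A(z_x,\cdot)$ for some nonzero $z_x\in Z$. Since $U$ is its own $A$-orthogonal complement in $Z$, we have $x\in U^\perp$ if and only if $z_x\in U$. This has probability less than $2^{-g}$.

The binary entropy of $1/50$ is less than $1/6$. Thus at most $2^{|E|/6}<2^g$ vectors have weight at most $|E|/50$, and a union bound finishes the proof. ∎

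### 3.2 The cover

Choose $\alpha_1,\dots,\alpha_g\in U^\perp$ representing a basis of $U^\perp/Z^\perp$. For $e\in E$ put $\alpha(e)=(\alpha_1(e),\dots,\alpha_g(e))$.

The graph $G$ has vertex set $V\times\mathbb F_2^g$. For each $e=vw\in E$ and each $z\in\mathbb F_2^g$, it has an edge joining $(v,z)$ to $(w,z+\alpha(e))$. These $2^g$ edges are the *lifts* of $e$. The graph $G$ is simple and cubic, with $N=n2^g$ vertices.

The lifts of the edges in $\alpha_i$ form the cut of $G$ defined by $\{(v,z):z_i=1\}$. Cuts of $X$ also lift to cuts. By linearity,
$$\text{every }x\in U^\perp\text{ lifts to a cut of }G.\tag{1}$$

**Lemma 5.** $\operatorname{ocr}(G)\le5N^2/n$.

*Proof.* Extend a basis $u_1,\dots,u_g$ of $U$ to a basis $u_1,\dots,u_{|E|}$ of $\mathbb F_2^E$. Let $u_1^*,\dots,u_{|E|}^*$ be the dual basis under the dot product. Since $A$ is alternating,
$$A=\sum_{i<j}A(u_i,u_j)\,(u_i^*\otimes u_j^*+u_j^*\otimes u_i^*).$$
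The terms with $j\le g$ vanish, and $u_j^*\in U^\perp$ for $j>g$. We can therefore write
$$A(e,f)=\sum_h\big(x_h(e)y_h(f)+y_h(e)x_h(f)\big),\qquad x_h\in U^\perp,\quad y_h\in\mathbb F_2^E.\tag{2}$$
By (1), each $x_h$ lifts to the cut defined by some set $S_h\subset V(G)$.

Draw $G$ with straight edges, placing the vertices $(v,z)$ in general position very close to $v$. If $e,f$ are independent in $X$, then any lifts $\tilde e,\tilde f$ are independent and cross exactly $M(e,f)$ times.

Now, for each $h$ and each lift $\tilde e$ of an edge $e$ with $y_h(e)=1$, pull $\tilde e$ over every vertex of $S_h$ other than its own endpoints.

Let $e,f$ be independent, with lifts $\tilde e,\tilde f$. The number of endpoints of $\tilde f$ in $S_h$ is $x_h(f)$ modulo 2. So the moves applied to $\tilde e$ change the crossing parity of this pair by $\sum_h y_h(e)x_h(f)$. Likewise, the moves applied to $\tilde f$ change it by $\sum_h y_h(f)x_h(e)$. By (2), the final parity is $M(e,f)+A(e,f)$. This is zero unless $\{e,f\}=\{e_i,f_i\}$ for some $i$.

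Thus every remaining odd pair lies over a single edge of $X$, over two adjacent edges, or over some $\{e_i,f_i\}$. There are at most $3n/2+3n+g\le5n$ such choices. Each accounts for at most $4^g=N^2/n^2$ pairs. ∎

**Lemma 6.** $G$ is a $\gamma$-expander for an absolute constant $\gamma>0$.

*Proof.* We use the usual character decomposition of an abelian cover (compare [1]). Given $\varphi:V(G)\to\mathbb R$ with sum zero, write
$$\varphi(v,z)=\sum_{u\in\mathbb F_2^g}\varphi_u(v)(-1)^{u\cdot z}.$$
By orthogonality of characters,
$$\|\varphi\|^2=2^g\sum_u\|\varphi_u\|^2,\qquad \sum_{pq\in E(G)}(\varphi(p)-\varphi(q))^2=2^g\sum_uQ_u(\varphi_u),$$
where
$$Q_u(\psi)=\sum_{e=vw\in E}\big(\psi(v)-(-1)^{u\cdot\alpha(e)}\psi(w)\big)^2.$$
The function $\varphi_0$ has sum zero, so $Q_0(\varphi_0)\ge\gamma_0\|\varphi_0\|^2$. It remains to bound $Q_u$ from below for $u\ne0$.

Given $\psi:V\to\mathbb R$, write $\psi=\sigma|\psi|$ with $\sigma:V\to\{\pm1\}$, and let $a$ be the mean of $|\psi|$. Expansion of $X$ gives
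$$\gamma_0\|\psi-a\sigma\|^2=\gamma_0\big\||\psi|-a\big\|^2\le Q_0(|\psi|)\le Q_u(\psi).\tag{3}$$

The edges contributing to $Q_u(\sigma)$ form the sum of a cut and a nontrivial linear combination of the $\alpha_i$. This vector lies in $U^\perp\setminus Z^\perp$. Each such edge contributes 4, so Lemma 4 gives $Q_u(\sigma)\ge4|E|/50\ge n/9$.

The function $\sqrt{Q_u}$ is a seminorm bounded by $\sqrt6\,\|\cdot\|$. Hence
$$\frac{a\sqrt n}{3}\le\sqrt{Q_u(a\sigma)}\le\sqrt{Q_u(\psi)}+\sqrt6\,\|\psi-a\sigma\|.$$
Together with (3), this gives
$$\|\psi\|\le a\sqrt n+\|\psi-a\sigma\|\le(3+9/\sqrt{\gamma_0})\sqrt{Q_u(\psi)}.$$
Take $\gamma=(3+9/\sqrt{\gamma_0})^{-2}$, which is less than $\gamma_0$. ∎

Applying Lemma 6 to centred indicator functions gives $b(G)\ge2\gamma N/9$. So (B1) gives $\operatorname{pcr}(G)=\Omega(N^2)$. Also $\log N=g+\log n\le n$, so Lemma 5 gives $\operatorname{ocr}(G)\le5N^2/\log N$.

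Finally, for large $k$ take the largest $g$ with $5N^2/\log N\le k$. Consecutive values of $N$ differ by a factor of at most 4, so $k<80N^2/\log N$. Hence $\Phi(k)=\Omega(N^2)=\Omega(k\log k)$. This proves Theorem 1. ∎

## 4. Proof of Theorem 2

In this section $H$ is a multigraph, possibly with loops, drawn on the oriented sphere. Its *rotation system* records the cyclic order of edge-ends at each vertex. Let $\kappa(H)$ be the least number of crossings in a drawing with the same rotation system. Subdividing an edge does not change $\kappa$, and $\kappa$ is additive over components.

The two edges of an odd pair are *partners*. An edge is *even* if it has no partner. Call $H$ *thin* if every edge has at most one partner.

A *split* of a vertex partitions its edge-ends into cyclic intervals, possibly empty, and gives each interval its own nearby vertex without creating crossings. The split is *separating* if the new vertices lie in distinct components. Edge deletions and splits preserve thinness, so this drawing style is monotone and split-compatible in the sense of [6].

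### 4.1 Elementary operations

Part (a) below is the rerouting argument used in [17]. Part (b) is the contraction used in [12].

**Lemma 7.**

(a) $\kappa(H)\le\kappa(H-e)+|E(H)|$ for every edge $e$.

(b) An even non-loop edge $e$ can be contracted without changing the odd pairs, and $\kappa(H)\le\kappa(H/e)$.

(c) If $H'$ arises from $H$ by a separating split, then $\kappa(H)\le\kappa(H')$.

*Proof.* (a) Consider the drawings with the given rotation system in which $H-e$ has $\kappa(H-e)$ crossings. Choose one with the fewest crossings on $e$.

Suppose $e$ crosses an edge $f$ at least twice. Take two of these crossings that are consecutive along $e$, and let $e'\subset e$ and $f'\subset f$ be the arcs between them. Count the crossings of each arc with edges other than $e$ and $f$.

If $e'$ has fewer, rerouting $f$ along $e'$ improves the drawing of $H-e$. Otherwise, rerouting $e$ alongside $f'$ reduces the number of crossings on $e$, since the two chosen crossings are replaced by at most one. Neither operation changes the rotation system, so both are impossible. Thus $e$ crosses each edge at most once.

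(b) Slide one endpoint of $e$ along $e$ to the other, extending its other edge-ends in a parallel bundle. Each extension crosses each old edge an even number of times, and the extensions do not cross one another. So all parities are preserved. In any drawing with the resulting rotation system, the contraction can be undone locally without crossings.

(c) Draw the components optimally. By a homeomorphism of the sphere, put the component of each new vertex in its own wedge. Place that vertex at the apex, with the gap between the last and first ends of its interval facing outwards. Then identify the apexes, arranging the wedges in the required cyclic order. ∎

**Lemma 8.** If $\operatorname{ocr}(G)=k$, then there is a thin $H$ with $2k$ edges and $\operatorname{cr}(G)\le\kappa(H)$.

*Proof.* Start from a drawing with $k$ odd pairs. We remove even edges one at a time, without changing the odd pairs or decreasing $\kappa$.

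An even non-loop edge is contracted. An even loop at $v$ is a simple closed curve, and every other edge starts and ends on the same side of it. Delete the loop and split $v$ according to the two sides. This split is separating. In the gluing of Lemma 7(c), the loop can be restored around one wedge without crossings.

Eventually every edge has a partner. Suppose an edge has partners $f_1,\dots,f_q$ with $q\ge2$. Subdivide it, before its first crossing, into consecutive edges $e_1,\dots,e_q$, so that all its crossings lie on $e_q$. Let $w_i$ be the new vertex between $e_i$ and $e_{i+1}$. For each $i<q$, pull $f_i$ over $w_i,\dots,w_{q-1}$.

Now $f_i$ is the only partner of $e_i$, and every other edge has as many partners as before. After doing this for all edges, each edge has exactly one partner and there are still $k$ odd pairs. ∎

### 4.2 One vertex of large degree

Splitting a vertex freely loses information about its rotation. The next lemma supplies splits that can be undone at no cost.

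To *open* a vertex $r$, remove a small disc around it. Its edge-ends become leaves on the boundary circle, called *ports*.

**Lemma 9.** Let $H$ be thin with at most $m$ edges. Suppose $r$ has degree $d\ge2$ and every other vertex has degree at most $D$, where $D\ge1$. After deleting at most $7\sqrt{mD}$ edges, there is a separating split of $r$ into vertices of degree at most $2d/3$.

*Proof.* Put $s=\sqrt{mD}$ and open $r$. Label the ports in cyclic order $p_1,\dots,p_a,q_b,\dots,q_1$, where $a=\lceil d/2\rceil$ and $b=\lfloor d/2\rfloor$. For $0\le i\le a$ and $0\le j\le b$, let
$$\Pi(i,j)=\{p_1,\dots,p_i,q_1,\dots,q_j\}.$$
Call $(i,j)$ *cheap* if $\Pi(i,j)$ can be disconnected from the other ports by deleting at most $3s$ edges. The pairs $(0,0)$ and $(a,b)$ are cheap.

Take a maximal chain of cheap pairs in the coordinatewise order. It has consecutive members $(i,j)$ and $(i',j')$ with $i+j\le d/2<i'+j'$. Put
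$$I=\{p_{i+1},\dots,p_{i'}\},\qquad I'=\{q_{j+1},\dots,q_{j'}\}.$$

We claim that there are fewer than $s$ edge-disjoint paths from $I$ to $I'$. Otherwise one such path $P$, say from $p_x$ to $q_y$, has at most $m/s$ edges. Delete all edges incident with vertices of $P$ and all partners of edges of $P$. This deletes at most $(2D+1)m/s\le3s$ edges, and isolates $p_x$ and $q_y$.

Suppose a path $Q$ still joins $\Pi(x,y-1)$ to a port outside that set. Then $Q$ is vertex-disjoint from $P$ and crosses it an even number of times. But the ends of $P$ and $Q$ alternate on the circle. Closing both paths by chords of the disc gives two closed curves with an odd number of crossings, which is impossible.

So $(x,y-1)$ is cheap. It lies strictly between $(i,j)$ and $(i',j')$, contradicting maximality. This proves the claim.

By Menger's theorem, fewer than $s$ edges separate $I$ from $I'$. Delete them, together with the two sets witnessing that $(i,j)$ and $(i',j')$ are cheap. The four intervals $\Pi(i,j)$, $I$, the complement of $\Pi(i',j')$, and $I'$ are now pairwise disconnected. Each has at most $\lceil d/2\rceil\le2d/3$ ports. They define the required split. ∎

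**Lemma 10.** There is an absolute constant $C$ with the following property. Let $D\ge1$, and let $H$ be thin with $m\ge1$ edges. If each component has at most one vertex of degree greater than $D$, then
$$\kappa(H)\le C\,m^{3/2}D^{1/2}\log(2m).$$

*Proof.* We use induction on $m$. The bound is superadditive in $m$, so we may assume that $H$ is connected. Let $r$ be a vertex of maximum degree, and obtain $J$ by opening $r$.

Subdivide every edge of $J$ twice, before its first crossing. The result is a simple graph with at most $4m$ vertices and at most $m$ odd pairs. Its squared degrees sum to at most $2mD+8m$.

Apply (B2) in four rounds, each time bisecting every part with more than one vertex. This cuts $O(\sqrt{mD}\log(2m))$ edges. Since $4(2/3)^4<1$, every final part has at most $m$ vertices.

Let $F$ be the set of edges of $H$ of which some piece was cut, and delete $F$. Each surviving edge has both its subdivision vertices in one part. Hence every component of $J-F$ has at most $m/2$ edges.

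Now work in $H-F$, and repeat the following step while some component has more than $m/2$ edges. This component is unique. It contains $r$, or one copy of $r$ made by an earlier split, and that vertex has degree at least 2. Indeed, otherwise the component would be a connected subgraph of $J-F$. Apply Lemma 9 to this component and this vertex.

The successive large components are nested, and the degree of the relevant copy of $r$ is multiplied by at most $2/3$ in each step. So there are $O(\log(2m))$ steps.

In total we have deleted $O(\sqrt{mD}\log(2m))$ edges and made only separating splits. Each resulting component is thin, has $m_i\le m/2$ edges, and has at most one vertex of degree greater than $D$. Note that $\sum_i m_i^{3/2}\le m^{3/2}/\sqrt2$. Lemma 7 and induction give
$$\kappa(H)\le\big(C_0+C/\sqrt2\big)\,m^{3/2}D^{1/2}\log(2m)$$
for an absolute constant $C_0$. Take $C=4C_0$. ∎

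### 4.3 Merging vertices of large degree

We would like to merge large-degree vertices by contracting a path between them. The obstacle is that two edges of the same path may form an odd pair. An exchange argument deals with this.

**Lemma 11.** Let $H$ be thin with at most $m$ edges. Let $S,T$ be disjoint vertex sets joined by $\lambda\ge1$ edge-disjoint paths. Then there is an $S$–$T$ path $P$, with no internal vertex in $S\cup T$, that has the following property. After deleting at most $16(m/\lambda)^2$ edges outside $P$, and then suppressing some internal vertices of $P$ that have degree 2, every edge of the path is even.

*Proof.* Choose $\lambda$ edge-disjoint $S$–$T$ paths of minimum total length. Subject to this, minimize the number of odd pairs whose two edges lie on the same path. By the first condition, no path has an internal vertex in $S\cup T$.

An internal vertex $v$ of a path $P$ divides it into an initial part $P^-$ and a final part $P^+$. Call $v$ *covered on $P$* if an edge of $P^-$ and an edge of $P^+$ are partners.

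Suppose $v$ is covered on $P$ and another path $Q$ of the family passes through $v$. Exchange the final parts of $P$ and $Q$ at $v$. The two resulting trails are paths, since otherwise the total length could be reduced. Write $o(\cdot,\cdot)$ for the number of odd pairs between two edge sets. The second minimality condition gives
$$1\le o(P^-,P^+)+o(Q^-,Q^+)\le o(P^-,Q^+)+o(Q^-,P^+).$$
So $Q$ contains a partner of an edge of $P$. By thinness, at most $|E(P)|+1$ paths of the family pass through $v$.

Put $L=2m/\lambda\ge2$, and call a path of the family *short* if it has at most $L$ edges. At least $\lambda/2$ paths are short. By the preceding paragraph,
$$\sum_{P\text{ short}}\ \sum_{v\text{ covered on }P}\deg(v)\le(L+1)\sum_v\deg(v)\le2m(L+1).$$
Hence the covered vertices of some short path $P$ have total degree at most $2L(L+1)$.

Delete every edge outside $P$ that is incident with a vertex covered on $P$ or is a partner of an edge of $P$. There are at most $2L(L+1)+L\le4L^2=16(m/\lambda)^2$ such edges. The covered vertices now have degree 2. Suppress them.

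If two edges of $P$ were partners, all vertices between them were covered. These two edges are now pieces of a single edge, and their crossings are self-crossings, which we remove. Every other pair involving an edge of $P$ crossed evenly. Thus every edge of the resulting path is even. ∎

By Lemma 7(b), this path can then be contracted to one vertex. The result is thin, and no other vertex gains degree.

### 4.4 Completing the proof

Let $\operatorname{ocr}(G)=k\ge1$. Take $H$ from Lemma 8, and put
$$m=2k,\qquad D=m^{3/5},\qquad\lambda=\lceil m^{4/5}\rceil.$$
Let $W$ be the set of vertices of degree greater than $D$. Then $|W|\le2m^{2/5}$.

While some partition $W=S\cup T$ admits $\lambda$ edge-disjoint $S$–$T$ paths, apply Lemma 11 and contract the path. In $W$, replace its two ends by the contracted vertex. Each step reduces $|W|$ by one, and vertices outside $W$ still have degree at most $D$. Altogether these steps delete at most
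$$2m^{2/5}\cdot16m^{2/5}=32m^{4/5}$$
edges.

When the process stops, Menger's theorem shows that the two sides of any bipartition of $W$ can be separated by fewer than $\lambda$ edges. Give the vertices of $W$ distinct binary labels of length $O(\log m)$, and delete such a cut for each coordinate. This deletes $O(m^{4/5}\log m)$ edges and leaves at most one vertex of $W$ in each component.

Lemma 10 applies to what remains. By Lemma 7, restoring each deleted edge costs at most $m$ crossings, and undoing the other operations costs nothing. Therefore
$$\operatorname{cr}(G)\le\kappa(H)\le m\cdot O(m^{4/5}\log m)+O(m^{3/2}D^{1/2}\log m)=O(m^{9/5}\log m).$$
This proves Theorem 2. ∎

## 5. Proof of Theorem 3

As in [7], we route a nonplanar graph through $G$. We first grow the two halves of each of its edges as random walks, and then force the halves to meet.

We may assume $\gamma\le1$. The lazy random walk on $G$ stays put with probability $1/2$ and otherwise moves to a uniformly random neighbour. Its transition matrix $P$ is symmetric and positive semidefinite. Its second largest eigenvalue is at most $1-\theta$, where $\theta=\gamma/6$. Put
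$$L=\lceil20\theta^{-1}\ln N\rceil,\qquad\eta=\theta/300,\qquad\rho=e^{-\theta L}\le N^{-20}.$$
For $S\subset V(G)$, obtain $P_S$ from $P$ by setting the rows and columns outside $S$ to zero. This matrix is positive semidefinite and has nonnegative entries. By interlacing, its largest eigenvalue is at most 1 and all its other eigenvalues are at most $1-\theta$.

Fix a drawing with $k$ odd pairs. Call vertices $u,v$ *related* if $u=v$, or if an edge at $u$ and an edge at $v$ form an odd pair. There are at most $N+8k$ ordered related pairs. It suffices to derive a contradiction, for $N>36$, from
$$N+8k\le\frac{\eta^2N^2}{18(L+1)}.\tag{4}$$

Map the six vertices of $K_{3,3}$ to independent uniformly random vertices of $G$. From each image run three independent lazy walks of length $L$, one for each incident edge of $K_{3,3}$.

Call the outcome *valid* if, whenever two walks belong to independent edges, no vertex of one is related to a vertex of the other. An edge of $K_{3,3}$ is *closed* if its two walks end at the same vertex. Order the nine edges, and let $p_i$ be the probability that the outcome is valid and the first $i$ edges are closed.

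**Step 1: $p_0\ge\sqrt\rho$.** Let $B$ be the set of vertices related to more than $\eta N/(18(L+1))$ vertices. By (4), $|B|\le\eta N$.

Expose the six starting points one at a time, each together with its three walks. Require these walks to avoid $B$ and all vertices related to a vertex of a previously exposed walk. If the earlier requirements hold, the allowed set $S$ has at least $(1-2\eta)N$ vertices.

One walk with a uniform start stays in $S$ with probability
$$\tfrac1N\langle\mathbf1,P_S^L\mathbf1\rangle\ge\big(\tfrac1N\langle\mathbf1,P_S\mathbf1\rangle\big)^L\ge(1-4\eta)^L.$$
The first inequality is Jensen's inequality applied to the spectral decomposition of $P_S$. By Jensen's inequality again, three walks with a common uniform start all stay in $S$ with probability at least $(1-4\eta)^{3L}$. Hence
$$p_0\ge(1-4\eta)^{18L}\ge e^{-\theta L/2}=\sqrt\rho.$$

**Step 2: $p_{i+1}\ge p_i/N-4\rho$.** Condition on the six starting points and on the sixteen walks that do not belong to edge $i+1$. We need only consider the case in which these walks satisfy the validity conditions among themselves and close the first $i$ edges. The outcome is then valid exactly when the two remaining walks stay in a set $S$ determined by the conditioning.

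Let these walks start at $a$ and $b$, and put $x=P_S^L\mathbf1_a$ and $y=P_S^L\mathbf1_b$. Both walks stay in $S$ with probability $\|x\|_1\|y\|_1$. They stay in $S$ and end at the same vertex with probability $\langle x,y\rangle$.

By Perron–Frobenius, $P_S$ has a nonnegative unit eigenvector $\psi$ for its largest eigenvalue. Write $x=\alpha\psi+x'$ and $y=\beta\psi+y'$, with $x',y'$ orthogonal to $\psi$. Then $0\le\alpha,\beta\le1$ and $\|x'\|_2,\|y'\|_2\le\rho$. Therefore
$$\langle x,y\rangle\ge\alpha\beta-\rho^2,\qquad \frac{\|x\|_1\|y\|_1}{N}\le\|x\|_2\|y\|_2\le(\alpha+\rho)(\beta+\rho).$$
It follows that $\langle x,y\rangle\ge\|x\|_1\|y\|_1/N-4\rho$. Averaging proves Step 2.

The two steps give
$$p_9\ge\sqrt\rho\,N^{-9}-36\rho>0,$$
because $\sqrt\rho\le N^{-10}$ and $N>36$. So some valid outcome closes all nine edges.

This outcome maps the edges of $K_{3,3}$ to walks in the drawing of $G$. Walks representing independent edges are vertex-disjoint and cross an even number of times, counted with multiplicity. A small perturbation gives a drawing of $K_{3,3}$ with no odd pair of independent edges, contradicting (HT). This proves Theorem 3. ∎

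## 6. What remains open

Theorems 1 and 2 give
$$c\,k\log k\le\Phi(k)\le C\,k^{9/5}\log k$$
for large $k$. The exact order of $\Phi$ is not determined here. By Theorem 3, cubic expanders with a fixed expansion constant cannot improve the lower bound.

Theorem 1 also shows that the factor $\log n$ in (B2) cannot be replaced by $o(\sqrt{\log n})$, in contrast with (B1). I do not know whether $\sqrt{\log n}$ suffices for all graphs.
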